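\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{rmks}[equation]{Remarks}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\sO}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}

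\title{Perfectoid towers and the $\FF_\ell$-Singer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in a tower of \'etale covers of a smooth projective variety over $\overline{\QQ}_p$ with perfectoid limit, the Betti numbers grow sublinearly outside the middle degree, uniformly for all local systems over all fields of characteristic different from $p$. It follows that the Singer conjecture with coefficients in an arbitrary field holds, in the limit over all finite covers, for every smooth projective complex variety with a semismall morphism to the moduli stack of abelian varieties.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $X$ be a smooth connected projective complex variety of dimension $d$. Along a tower of finite Galois covers $X_j\to X$ converging to the universal cover, the numbers $b_i(X_j,\QQ)/[X_j:X]$ tend to the $L^2$-Betti numbers of $X$ \cite{Luc94}. For $i\neq d$ these vanish if $X$ is K\"ahler hyperbolic \cite{Gro91}, and the Singer conjecture predicts that they vanish if $X$ is aspherical. One can form the same quotients with coefficients in $\FF_\ell$. L\"uck conjectured that for aspherical spaces the limit does not depend on the field \cite{Luc16}, and the resulting vanishing statement is the \emph{$\FF_\ell$-Singer conjecture} of \cite{AOS21}. Harmonic forms give no access to it. For odd $\ell$ it fails for general closed aspherical manifolds \cite{AOS21}, even if the fundamental group is hyperbolic and the limit is taken over the directed set of all finite covers \cite{AOS23}. The problem is thus to decide for which geometric classes of manifolds it is true.

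Most positive results rest on a supply of abelian covers or of amenable subgroups. Subvarieties of abelian varieties are governed by generic vanishing \cite{BSS18}, with sharp growth rates in \cite{RS26}. Real hyperbolic manifolds with virtually RFRS fundamental group are treated in \cite{Che26}. For non-uniform arithmetic lattices one has vanishing below the rational rank \cite{ABFG25}, and for lattices of higher rank one has it in degree one \cite{FMW23}.

A different source of vanishing, and the closest to ours, is Scholze's theorem that Shimura varieties of Hodge type become perfectoid at infinite level at $p$. It kills the compactly supported $\FF_p$-cohomology above the middle degree at infinite level (\cite{Sch15}; see also \cite{Rei19, Esn21}). By Iwasawa theory this gives sublinear growth of the corresponding $\FF_p$-Betti numbers in the tower of $p$-power level, cf.\ \cite{CE12}. The argument does not control arbitrary further covers. Nor does it apply to $\ell\ne p$, since in a pro-$p$ tower the pullback maps on $\FF_\ell$-cohomology are injective. We show that perfectoid geometry nevertheless bounds the \emph{growth} of this cohomology.

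\begin{thm}[Theorem~\ref{tower}]\label{mainA}
Let $(X_n)$ be a perfectoid tower of projective varieties over $\overline{\QQ}_p$, \'etale of degree $\delta_n$ over an open subset $X_0^\circ\subset X_0$. Let $Y\to X_0^\circ$ be a morphism of varieties and $Y_n=Y\times_{X_0}X_n$. There is a sequence $\varepsilon_n\to0$ such that
$$\dim H^i_c(Y_n,\sL)\le \varepsilon_n\,\delta_n\,\rk\sL\qquad\text{for } i>\dim (Y\times_{X_0}Y),$$
for every local system $\sL$ on $Y_n$ over every field of characteristic different from $p$.
\end{thm}

Uniformity in $\sL$ allows one to pass to arbitrary further covers, and so to combine two primes $p$. This removes the restriction on the characteristic. Let $\sA_g$ be the moduli stack of principally polarized abelian varieties of dimension $g$. Recall that $X\to\sA_g$ is \emph{semismall} if $\dim(X\times_{\sA_g}X)=\dim X$; finite morphisms are semismall.

\begin{thm}[Theorem~\ref{singer}, Corollary~\ref{limit}]\label{mainB}
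Let $X$ be a smooth connected projective complex variety of dimension $d$ with a semismall morphism to $\sA_g$. Then, over the directed set of connected finite \'etale covers $X'\to X$, and uniformly in the field $\Lambda$,
$$\lim_{X'}\frac{b_i(X',\Lambda)}{[X':X]}=\begin{cases}0& i\neq d,\\ (-1)^d\chi(X)& i=d.\end{cases}$$
\end{thm}

This is the Singer property, in the form studied in \cite{AOS23}, over every field. If $\pi_1(X)$ is residually finite, it also gives L\"uck approximation in every characteristic along cofinal towers. It applies to compact Shimura varieties of abelian type, in particular to all closed arithmetic complex hyperbolic manifolds, with no congruence condition on the covers. It applies as well to Kodaira fibrations, to complete smooth subvarieties of moduli spaces of curves, and to every smooth variety which is finite over a product of these (Remarks~\ref{examples}).

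\medskip

Both theorems come from an estimate for a single cover (Theorem~\ref{estimate}). Let $V\subset\PP^d$ be the complement of a hypersurface and $U\to V$ a finite \'etale cover of degree $\delta$. Suppose that the reduction of its normalized model factors through the $q$-th power Frobenius of $\PP^d$. Then the Betti number of $U$ in degree $d-i$ is $O(\delta/q^i)$, with a constant depending only on $V$. In a perfectoid tower one can take $q$ arbitrarily large.

To prove the estimate we construct on $U$ a linear system of degree bounded independently of $q$, whose reduction contains all forms of degree $q$ in the $q$-th roots of the coordinates. This uses Bhatt's vanishing theorem for absolute integral closures \cite{Bha20}, in the manner of the global generation results of \cite{BMP+20, HLS21}. In characteristic zero the complement of a member has middle Betti number $O(\delta)$, because the degree is bounded. In characteristic $p$ there are members which contain about $q$ parallel hyperplanes, and each of these contributes separately to the cohomology of the nearby cycles. Semicontinuity forces the contribution of one hyperplane to be $O(\delta/q)$, and the weak Lefschetz theorem finishes the proof.

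\medskip

We bound the number of generators of the integral homology outside the middle degree, but not the order of its torsion. We say nothing about towers which do not dominate congruence covers of growing level, and the case of a general aspherical projective manifold is left open.

\section{Generalities on divisible morphisms and perfectoid towers}

Let $C=\overline{\QQ}_p$, with valuation ring $O$, maximal ideal $\fm$, residue field $k$ and completion $\CC_p$. We fix an isomorphism of fields $C\simeq\CC$. A \emph{variety} is a reduced separated scheme of finite type over $C$. A \emph{local system} on it is a locally constant sheaf of finite-dimensional vector spaces on the space of complex points, and its \emph{rank} is the largest dimension of a stalk. The letter $q$ denotes a power of $p$. ``General'' means belonging to a suitable dense Zariski open set.

Let $x=(x_0:\dots:x_N):Z\to\PP^N$ be a morphism from a variety. Let $A_i$ be the ring of regular functions on $\{x_i\ne0\}\subset Z$ which are integral over $O[x_0/x_i,\dots,x_N/x_i]$. The schemes $\Spec A_i$ glue to the normalization $\mathcal Z$ of $\PP^N_O$ in $Z$. Its special fibre $\mathcal Z_k$ is reduced. Indeed, if $c^n\in\fm A_i$, then $c^n\in\varpi^nA_i$ for some nonzero $\varpi\in\fm$, and so $c/\varpi\in A_i$.

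\begin{defn}
The morphism $x$ is \emph{$q$-divisible} if $x_j/x_i$ is a $q$-th power in $A_i/\fm A_i$ for all $i,j$.
\end{defn}

\begin{lem}\label{perm}
Let $x:Z\to\PP^N$ be $q$-divisible.
\begin{itemize}
\item[\rm(i)] The composite of $x$ with any morphism $Z'\to Z$ is $q$-divisible.
\item[\rm(ii)] Let $l=(l_0:\dots:l_d)$ be given by linear forms over $O$ without common zero on the closure $\mathcal W$ of $x(Z)$ in $\PP^N_O$. Then $l\circ x:Z\to\PP^d$ is $q$-divisible.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is clear. In (ii) the morphism $\mathcal W\to\PP^d_O$ is finite, so $\mathcal Z$ is also the normalization of $\PP^d_O$ in $Z$. As $k$ is perfect, $l_j/l_i$ is locally a $q$-th power on the open subset $\{l_i\neq0\}$ of $\mathcal Z_k$. On a reduced $k$-scheme $q$-th roots are unique, so the local roots glue.
\end{proof}

\begin{defn}
A \emph{tower} is a sequence $X_0\leftarrow X_1\leftarrow\cdots$ of finite surjective morphisms of projective varieties, together with an open subset $X_0^\circ\subset X_0$ over which each $X_n\to X_0$ is \'etale of constant degree $\delta_n$. It is \emph{perfectoid} if there is a perfectoid space $X_\infty$ over $\CC_p$ with $X_\infty\sim\varprojlim X_n^{\rm ad}$ in the sense of \cite[Definition~2.4.1]{SW13}.
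\end{defn}

The last condition means that $|X_\infty|=\varprojlim|X_n^{\rm ad}|$, and that $X_\infty$ is covered by affinoids $W$ with the following density property: the functions coming from affinoids of the $X_n^{\rm ad}$ which contain the image of $W$ are dense in $\sO(W)$. Rational subsets of $W$ inherit this property.

\begin{thm}[Scholze, {\cite[Theorem~4.1.1]{Sch15}}]\label{scholze}
Let $N\ge3$ be prime to $p$. The minimal compactifications of the Siegel modular varieties of genus $g$ and principal level $Np^n$ form a perfectoid tower, in which $X_0^\circ$ is the open Siegel modular variety.
\end{thm}

Perfectoid spaces enter our proofs only through the next statement.

\begin{prop}\label{roots}
Let $(X_n)$ be a perfectoid tower. There are an integer $n_0$ and a finite morphism $x:X_{n_0}\to\PP^N$ such that, for each $q$, the composite $X_n\to\PP^N$ is $q$-divisible for all large $n$.
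\end{prop}

\begin{proof}
Let $L$ be very ample on $X_0$. Cover $X_\infty$ by finitely many affinoid perfectoid subsets $W$ with the density property, on each of which some global section of $L$ vanishes nowhere. Being quasi-compact, they are preimages of open subsets of $X_{n_0}^{\rm ad}$ for some $n_0$. Lemma~\ref{refine} gives a finite morphism $x:X_{n_0}\to\PP^N$, defined by sections of a power of $L$, such that each affinoid
$$B_i=\{|x_j|\le|x_i|\text{ for all }j\}$$
lies in one of these open subsets. Let $B_{i,n}$ be its preimage in level $n\le\infty$. Then $B_{i,\infty}$ is a rational subset of some $W$. It is therefore affinoid perfectoid \cite[Theorem~6.3]{Sch12}, and $\bigcup_{n<\infty}\sO(B_{i,n})$ is dense in $\sO(B_{i,\infty})$. In turn, the regular functions on $\{x_i\neq0\}\subset X_n$ are dense in $\sO(B_{i,n})$.

Frobenius is surjective on $\sO(B_{i,\infty})^\circ/p$, so there is a power-bounded $f$ with $|f^q-x_j/x_i|\le|p|$. For large $n$ choose a regular function $c$ on $\{x_i\ne0\}\subset X_n$ with $|c-f|\le|p|$ on $B_{i,\infty}$. Since $B_{i,\infty}\to B_{i,n}$ is surjective, $c$ and $(c^q-x_j/x_i)/p$ are bounded by $1$ on $B_{i,n}$. By Lemma~\ref{lift}\,(ii) both lie in $A_i$.
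\end{proof}

\section{Construction of linear systems}\label{sec:systems}

In this section and the next two, $d\ge1$ and $V\subset\PP^d$ is the complement of the zero locus of a nonzero form $\Delta$ of degree $\gamma\geq1$. For a connected finite \'etale cover $\pi:U\to V$ we write $\overline U$ for the normalization of $\PP^d$ in $U$, and $\sO(m)$ for the pullback of $\sO_{\PP^d}(m)$. The variety $U$ is smooth and affine. The index $\alpha$ runs through the elements of $\mathbb N^{d+1}$ with sum $q$.

\begin{prop}\label{system}
Suppose $U\to\PP^d$ is $q$-divisible. There are functions $a_0,\dots,a_M$ on $U$ without common zero, and sections $b_{\alpha\beta}\in H^0(U,\sO(1))$ for $0\le\beta\le M$, with the following properties.
\begin{itemize}
\item[\rm(i)] $\Delta a_\beta$ and $\Delta b_{\alpha\beta}$ extend to sections of $\sO(\gamma)$ and $\sO(\gamma+1)$ on $\overline U$.
\item[\rm(ii)] Let $z\in U(C)$. Write $\pi(z)=(u_0^q:\dots:u_d^q)$ with $\max|u_i|=1$, and trivialize $\sO(1)$ at $z$ by these coordinates. Then
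$$|b_{\alpha\beta}(z)-u^\alpha a_\beta(z)|<\max_{\beta'}|a_{\beta'}(z)|.$$
\end{itemize}
\end{prop}

The sections will come from linear forms on an absolute integral closure. Let $E/\QQ_p$ be a finite extension, with ring of integers $O_E$ and uniformizer $\varpi$, and put $P=\PP^d_{O_E}$. Let $\Omega$ be an algebraic closure of the function field of $U$, and let $\sR^+$ be the integral closure of $\sO_P$ in $\Omega$. It is a quasi-coherent $\sO_P$-algebra. We use the following case of Bhatt's theorem \cite[Theorem~1.3]{Bha20}, obtained by passing to the limit over the finite covers of $P$:
\begin{equation}\label{bhatt}
H^i\big(P,(\sR^+/p)(m)\big)=0\qquad\text{for } i<d,\ m<0.
\end{equation}
Put $\Theta=\Hom_{\sO_P}(\sR^+,\sO_P)$. The next lemma is a variant of the Castelnuovo--Mumford argument of \cite{HLS21}.

\begin{lem}\label{forms}
{\rm(i)} There is $\lambda\in\Theta$ with $\lambda(1)=1$.

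{\rm(ii)} For $n\geq0$, every homomorphism $\sR^+\to\sO_P(n)$ is a finite sum $\sum f_j\lambda_j$ with $\lambda_j\in\Theta$ and $f_j\in H^0(P,\sO_P(n))$.
\end{lem}

\begin{proof}
Let $\sB=\sR^+/\varpi$. The sheaf $\sR^+/p$ is a successive extension of copies of $\sB$, so the lowest nonzero cohomology group of $\sB(m)$ injects into the cohomology of $(\sR^+/p)(m)$. Thus \eqref{bhatt} holds for $\sB$. It follows that for $n\ge0$ the module
$$M_n=H^d\big(P,\sR^+(-d-1-n)\big)$$
is torsion free, with $M_n/\varpi=H^d(P,\sB(-d-1-n))$. Serre duality in top degree holds for all quasi-coherent sheaves on $P$ and gives
$$\Hom_{\sO_P}(\sR^+,\sO_P(n))=\Hom_{O_E}(M_n,O_E).$$

For $m\le0$ consider the exact Koszul complex on $x_0,\dots,x_d$:
$$0\to\sB(m-d-1)\to\sB(m-d)^{d+1}\to\dots\to\sB(m-1)^{d+1}\to\sB(m)\to0.$$
All terms but the last have cohomology in degree $d$ only. Hence
$$H^0(P,\sB(m))\simeq\ker\big(H^d(P,\sB(m-d-1))\to H^d(P,\sB(m-d))^{d+1}\big).$$
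For $m=-n-1$ the left side vanishes, so $(x_0,\dots,x_d):M_{n+1}\to M_n^{d+1}$ is injective modulo $\varpi$. For $m=0$, compare with the same isomorphism for $\sO_P/\varpi$. As $1\ne0$ in $H^0(P,\sB)$, the map $O_E=H^d(P,\sO_P(-d-1))\to M_0$ is injective modulo $\varpi$.

A map of torsion-free $O_E$-modules which is injective modulo $\varpi$ becomes split injective after $\varpi$-adic completion, as one sees by lifting bases. It therefore induces a surjection on $\Hom(-,O_E)$. Applied to the second map this gives (i). Applied to the first it gives (ii), by induction on $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{system}]
Let $D_i=\{x_i\neq0\}\subset P$. Choose $\xi_j\in\Omega$ with $\xi_j^q=x_j/x_0$, and put $s_\alpha=x_0\xi^\alpha$. Since $s_\alpha^q=x^\alpha$, this is a global section of $\sR^+(1)$, and $s_\alpha/x_i=\prod_j(\xi_j/\xi_i)^{\alpha_j}$. Choose $c_{ij}\in A_i$ with $c_{ij}^q\equiv x_j/x_i$ modulo $\fm A_i$, and put $c_{i\alpha}=\prod_jc_{ij}^{\alpha_j}$. The $q$-th power of $c_{ij}-\xi_j/\xi_i$ lies in $\fm\sR^+(D_i)$, and this ideal is radical. The ring $\sR^+(D_i)$ does not depend on $E$. We may thus take $E$ so large that $\Delta$, $U$ and the $c_{ij}$ are defined over $E$, and that
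\begin{equation}\label{approx}
s_\alpha/x_i=c_{i\alpha}+\varpi w_{i\alpha}\qquad\text{with } w_{i\alpha}\in\sR^+(D_i).
\end{equation}
Let $\sR\subset\sR^+$ be the integral closure of $\sO_P$ in the function field of the model $U_E$. It is coherent, and $c_{i\alpha}\in\sR(D_i)$.

As $U_E\to V_E$ is \'etale, a homomorphism $\mu:\sR^+\to\sO_P(n)$ determines a unique section $t(\mu)$ of $\sO(n)$ on $U_E$ with
$$\mu(f)=\Tr_{U_E/V_E}\big(t(\mu)f\big)\qquad\text{for } f\in\sO(U_E).$$
The construction is local on $P$ and $\sO_P$-linear, and $t(\mu(c\,\cdot))=c\,t(\mu)$ for local sections $c$ of $\sR$. The $O_E$-module $\Hom(\sR,\sO_P)$ is finitely generated, so we can choose $\lambda_0,\dots,\lambda_M\in\Theta$ which generate the image of $\Theta$ in it. We define
$$a_\beta=t(\lambda_\beta),\qquad b_{\alpha\beta}=t\big(\lambda_\beta(s_\alpha\,\cdot)\big).$$

Locally on $\PP^d_E$ these lie in the inverse different of $\overline U_E$. In characteristic zero the different has order $e-1$ along a boundary divisor of ramification index $e$, while $\Delta$ has order at least $e$. Since $\overline U_E$ is normal, (i) follows.

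Let $w\in\sR^+(D_i)$. For large $n$ the section $x_i^nw$ extends to a global section of $\sR^+(n)$. Lemma~\ref{forms}\,(ii), applied to $\lambda_\beta(x_i^nw\,\cdot)$, shows that $t(\lambda_\beta(w\,\cdot))$ is an $\sO_P(D_i)$-linear combination of $a_0,\dots,a_M$. By \eqref{approx} we get
$$b_{\alpha\beta}/x_i-c_{i\alpha}a_\beta\ \in\ \varpi\sum_{\beta'}\sO_P(D_i)\,a_{\beta'}.$$
Given $z$, choose $i$ with $|u_i|=1$. The functions in $\sO_P(D_i)$ take values in $O$ at $\pi(z)$, and $c_{ij}(z)\equiv u_j/u_i$ modulo $\fm$. Hence $u_i^qc_{i\alpha}(z)\equiv u^\alpha$. This proves (ii), once we know that the $a_\beta$ have no common zero.

To see this, let $U'\to V_E$ be the Galois closure of $U_E$ inside $\Omega$, and define $t'$ as above for $U'$. Let $I\subset\sO(U')$ be the $\sO(V_E)$-span of $t'(\Theta)$. Every function on $U'$, multiplied by a power of $\Delta$ and a nonzero constant, extends to a global section of some $\sR^+(n)$. So $I$ is an ideal, by Lemma~\ref{forms}\,(ii). It is stable under the Galois group, because the automorphisms of $\Omega$ over the function field of $P$ act on $\Theta$. Its zero set is therefore a union of fibres of $U'\to V_E$. On the image of such a fibre $\lambda(1)=\Tr\,t'(\lambda)$ vanishes for every $\lambda\in\Theta$. By Lemma~\ref{forms}\,(i) the zero set is empty, so $1\in I$. Finally $t(\lambda)=\Tr_{U'/U_E}t'(\lambda)$. Thus the nonzero constant $[U':U_E]$ lies in the $\sO(V_E)$-span of the $a_\beta$.
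\end{proof}

\section{Cohomology of hypersurface complements}

In this section the coefficients are a finite field of characteristic different from $p$. Complexes are bounded and constructible, functors are derived, Tate twists are omitted, and $\DD$ is Verdier duality. We use three standard facts.
\begin{itemize}
\item[(P1)] If $f$ is affine, then $f_!$ preserves ${}^pD^{\ge0}$ and $f_*$ preserves ${}^pD^{\le0}$. If $f$ is also quasi-finite, then $f_!$ preserves perverse sheaves. If $K\in{}^pD^{\ge0}$ and $Z$ is locally defined by one equation, then $K|_Z[-1]\in{}^pD^{\ge0}$ \cite[\S4.1]{BBD82}.
\item[(P2)] For schemes of finite presentation over $O$, the nearby cycle functor $\Psi$ commutes with smooth pullback and proper pushforward, and preserves perverse sheaves \cite[\S4]{Ill94}.
\item[(P3)] Let $K$ be a complex on a product of projective spaces, and let $i:Q\hookrightarrow\prod\PP^{n_j}$ be cut out by $c$ general linear forms on the factors. Then $i^!K\simeq i^*K[-2c]$. In particular $\DD(K|_Q[-c])\simeq(\DD K)|_Q[-c]$, and $K|_Q[-c]$ is perverse if $K$ is.
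\end{itemize}
For (P3), the universal linear section is smooth over the ambient space. So the isomorphism holds on it by relative purity, and passes to a general member by generic base change \cite[Th\'eor\`eme~1.9]{Del77}.

\subsection{Semicontinuity}

For $K\in{}^pD^{\geq0}(\PP^R)$ and a hyperplane $H$, put $h(K,H)=\dim H^0_c(\PP^R\smallsetminus H,K)$. Let $h(K)$ be its value for general $H$. Part (i) of the next lemma is a case of the semicontinuity for sheaves of perverse origin in \cite{Kat03}. The same proof gives (ii).

\begin{lem}\label{semi}
Let $K\in{}^pD^{\ge0}(\PP^R_C)$.
\begin{itemize}
\item[\rm(i)] $h(K,H)\le h(K)$ for every hyperplane $H\subset\PP^R_C$.
\item[\rm(ii)] $h(\Psi K,H)\le h(K)$ for every hyperplane $H\subset\PP^R_k$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\check\PP$ be the dual projective space, and let $p_1,p_2$ be the projections from the complement of the incidence variety in $\PP^R\times\check\PP$. The complex $G(K)=p_{2!}p_1^*K$ has stalk $R\Gamma_c(\PP^R\smallsetminus H,K)$ at $H$. As $p_1$ is smooth of relative dimension $R$ and $p_2$ is affine, $G(K)[R]\in{}^pD^{\ge0}(\check\PP_C)$. So $G(K)$ has no cohomology sheaves in negative degrees. Moreover, if $i$ is the inclusion of a proper closed subset, then $i^!G(K)$ has none in degrees $\le0$. Thus $\mathcal G=\mathcal H^0G(K)$ has no nonzero local section with nowhere dense support. In other words $\mathcal G$ injects into $R^0j_*j^*\mathcal G$, where $j$ is the inclusion of a dense open set on which $\mathcal G$ is locally constant of rank $h(K)$. It follows that
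\begin{equation}\label{sections}
\dim\Gamma(S,\mathcal G)\le h(K)
\end{equation}
for every integral scheme $S$ which is a filtered limit of affine \'etale $\check\PP_C$-schemes.

For (i), take for $S$ the strict localization of $\check\PP_C$ at $H$. For (ii), note that $\PP^R\times\check\PP$ and the incidence variety are both smooth over $\PP^R_O$ and proper over $\check\PP_O$. So $G(\Psi K)\simeq\Psi G(K)$ by (P2). Hence $h(\Psi K,H)=\dim\Gamma(S,\mathcal G)$, where $S$ is the generic fibre of the strict localization of $\check\PP_O$ at $H$. This scheme is integral because $\check\PP_O$ is normal, and \eqref{sections} applies.
\end{proof}

\begin{lem}\label{charzero}
For each $m\ge1$ there is a constant $c(V,m)$ with the following property. Let $\pi:U\to V$ be connected finite \'etale of degree $\delta$, let $\sL$ be a local system of rank $r$ on $U$, and let $0\ne s\in H^0(\overline U,\sO(m))$. Then
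$$\dim H^d_c(U\smallsetminus\{s=0\},\sL)\le c(V,m)\,r\delta.$$
\end{lem}

\begin{proof}
Let $\phi:U\to\PP^R$ be defined by the complete linear system. It is affine, so $\phi_!\sL[d]\in{}^pD^{\geq0}$. By Lemma~\ref{semi}\,(i) the left side is largest for general $s$.

Choose a resolution $\widetilde U\to\overline U$ in which $U$ is the complement of a simple normal crossings divisor. Let $T$ be the set of sections whose divisor on $\widetilde U$ is smooth and transversal to all boundary strata. It is Zariski open in $H^0(\overline U,\sO(m))$, hence connected. The complements $U\smallsetminus\{s=0\}$ form a topological fibre bundle over $T$, so the left side is constant on $T$. By Bertini's theorem $T$ contains the pullback of a general form $s_0$ of degree $m$ on $\PP^d$. For this section Poincar\'e duality identifies our group with $H_d(V\smallsetminus\{s_0=0\},\pi_*\sL)$. For general $s_0$ the space $V\smallsetminus\{s_0=0\}$ has the homotopy type of a fixed finite CW complex, and we take for $c(V,m)$ the number of its cells.
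\end{proof}

\subsection{Parallel hyperplanes}

We write $b(Z,K)=\sum_n\dim H^n(Z,K|_Z)$. The second half of the next proof is an induction on hyperplane sections of the kind used in \cite{Kat01, RS26}.

\begin{prop}\label{parallel}
Let $q>d$, and let $K$ be a perverse sheaf on $\Pi=\PP^d_k\times\PP^M_k$ whose support has dimension at most $d$. Suppose that
$$\dim H^0_c(\Pi\smallsetminus D,K)\le B$$
for every effective divisor $D$ of bidegree $(q,d+1)$. Then for a general linear subspace $L\subset\PP^d_k$ of codimension $i$, with $1\le i\le d$,
$$b(L\times\PP^M_k,K)\le(14d)^d\,B/q^i.$$
\end{prop}

\begin{proof}
Let $l_0,l_1,\dots$ and $m_0,m_1,\dots$ be general linear forms on the two factors. Let $W=\{l_0m_0\ne0\}$, an affine open subset of $\Pi$, and put
$$Q_{j,s}=\{l_1=\dots=l_j=m_1=\dots=m_s=0\},\qquad K_{j,s}=K|_{Q_{j,s}}[-j-s],$$
$$b_{j,s}=b(Q_{j,s},K),\qquad h_{j,s}=\dim H^0_c(Q_{j,s}\cap W,K_{j,s}).$$
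By constructibility these numbers do not depend on the general forms. They vanish for $j+s>d$. Put $t=\lfloor(q-1)/d\rfloor$, so that $t\ge1$ and $t\ge q/2d$. We claim that
\begin{equation}\label{pigeon}
t^j\,h_{j,s}\le B.
\end{equation}

Let $W'$ be affine, $K'\in{}^pD^{\ge0}(W')$, and $Z\subset W'$ the zero locus of a function. Then $H^{-1}_c(W',K')=0$ by (P1), so $H^0_c(Z,K'[-1])$ injects into $H^0_c(W'\smallsetminus Z,K')$. Iterating, we get for zero loci $Z_1,\dots,Z_n$ of functions on $W$ an injection
\begin{equation}\label{inject}
H^0_c(Z_1\cap\dots\cap Z_n,K[-n])\hookrightarrow H^0_c\big(W\smallsetminus(Z_1\cup\dots\cup Z_n),K\big).
\end{equation}
Assume $j+s\le d$, and fix a set $T\subset k$ with $t$ elements. Apply \eqref{inject} to the $j$ divisors $\prod_{c\in T}(l_a-cl_0)=0$, for $1\le a\le j$, and the $s$ divisors $m_b=0$, for $1\le b\le s$. The complement of their union in $W$ is the complement in $\Pi$ of the divisor
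$$l_0^{\,q-jt}\prod_{a=1}^j\prod_{c\in T}(l_a-cl_0)\cdot m_0^{\,d+1-s}m_1\cdots m_s=0,$$
which has bidegree $(q,d+1)$. So the right side of \eqref{inject} has dimension at most $B$. The intersection on the left is a disjoint union of linear sections of $W$, indexed by $(c_a)\in T^j$. Each substitution $l_a\mapsto l_a-c_al_0$ is an automorphism of the space of tuples of forms. So for a general choice of the forms all $t^j$ sections are general, and each contributes $h_{j,s}$. This proves \eqref{pigeon}.

Next let $\partial=Q_{j,s}\smallsetminus W$, a union of two general hyperplane sections of $Q_{j,s}$. By Mayer--Vietoris and (P3), both $b(\partial,K_{j,s})$ and $b(\partial,\DD K_{j,s})$ are at most
$$\sigma=b_{j+1,s}+b_{j,s+1}+b_{j+1,s+1}.$$
The perverse sheaves $K_{j,s}$ and $\DD K_{j,s}$ have no compactly supported cohomology in negative degrees on the affine set $Q_{j,s}\cap W$. The exact sequence of the pair $(Q_{j,s},\partial)$ thus gives
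$$\sum_{n\le0}\dim H^n(Q_{j,s},K_{j,s})\le h_{j,s}+\sigma,\qquad\sum_{n<0}\dim H^n(Q_{j,s},\DD K_{j,s})\le\sigma.$$
By duality the second sum accounts for the positive degrees of $K_{j,s}$. Hence $b_{j,s}\le h_{j,s}+2\sigma$. Descending induction on $j+s$ and \eqref{pigeon} now give
$$b_{i,0}\le7^d\max_{j\ge i,\ s\geq0}h_{j,s}\le7^dB/t^i\le(14d)^dB/q^i.\qedhere$$
\end{proof}

\section{The estimate for one cover}

\begin{thm}\label{estimate}
There is a constant $c(V)$ with the following property. Let $\pi:U\to V$ be finite \'etale of degree $\delta$, and suppose that $U\to\PP^d$ is $q$-divisible. Let $\sL$ be a local system of rank $r$ on $U$, over a field $\Lambda$ of characteristic different from $p$. Then for $i\ge1$,
$$\dim H^{d+i}_c(U,\sL)\le c(V)\,\frac{r\delta}{q^i}.$$
\end{thm}

\begin{proof}
We may assume that $i\le d$, and by Lemma~\ref{perm}\,(i) that $U$ is connected. The group in question is $H_{d-i}(V,\pi_*\sL)$, which is computed by the chain complex of a finite CW model of $V$. This gives the assertion for $q\le d$, so we assume $q>d$. It also reduces us to finite $\Lambda$. Indeed, the monodromy of $\sL$ is defined over a finitely generated subring of $\Lambda$ containing $1/p$. After we invert one more element, the ranks of the differentials are unchanged modulo any maximal ideal, and the residue fields are finite of characteristic different from $p$. We now regard $\sL$ as an \'etale sheaf.

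Take $a_\beta$ and $b_{\alpha\beta}$ as in Proposition~\ref{system}, and let $a^\nu$ run through the monomials of degree $d$ in $a_0,\dots,a_M$. By part (ii) of that proposition the sections $b_{\alpha\beta}a^\nu$ have no common zero. They define a morphism $\psi:U\to\PP^R$. By part (i), their products with $\Delta^{d+1}$ extend to sections of $\sO(m)$ on $\overline U$, where $m=(d+1)\gamma+1$. Lemma~\ref{charzero} gives
\begin{equation}\label{upper}
h(\psi_!\sL[d])\le B:=c(V,m)\,r\delta.
\end{equation}

Let $\theta=(\pi,\psi):U\to\PP^d\times\PP^R$. It is affine and quasi-finite, so $\Psi\theta_!\sL[d]$ is a perverse sheaf on $\PP^d_k\times\PP^R_k$. It is supported on the special fibre of the closure of $\theta(U)$ over $O$, which has dimension $d$. Put $\Pi=\PP^d_k\times\PP^M_k$ and define
$$F:\PP^d_k\to\PP^d_k,\quad u\mapsto(u_i^q),\qquad\qquad v:\Pi\to\PP^R_k,\quad(u,y)\mapsto(u^\alpha y_\beta y^\nu).$$
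The morphism $v$ is the Segre--Veronese embedding of bidegree $(q,d+1)$, with some coordinates repeated. So $\iota=(F\circ\mathrm{pr}_1,v)$ is a closed immersion of $\Pi$ into $\PP^d_k\times\PP^R_k$.

Let $z\in U(C)$, with $u$ as in Proposition~\ref{system}\,(ii). Choose $\beta_0$ with $|a_{\beta_0}(z)|$ maximal and put $y_\beta=a_\beta(z)/a_{\beta_0}(z)$. Then
$$b_{\alpha\beta}(z)\,a^\nu(z)/a_{\beta_0}(z)^{d+1}\equiv u^\alpha y_\beta y^\nu\pmod\fm,$$
so $\theta(z)$ specializes to a point of $\iota(\Pi)$. By Lemma~\ref{lift}\,(i) the whole special fibre of the closure of $\theta(U)$ lies in $\iota(\Pi)$ as a set. Therefore
$$\Psi\theta_!\sL[d]=\iota_*K$$
for a perverse sheaf $K$ on $\Pi$ whose support has dimension at most $d$. Put $K_1=\mathrm{pr}_{1*}K$, and view $\pi$ as a morphism to $\PP^d$. Pushing forward to the two factors, we obtain
\begin{equation}\label{push}
v_*K\simeq\Psi\psi_!\sL[d],\qquad F_*K_1\simeq\Psi\pi_!\sL[d].
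\end{equation}

Every divisor of bidegree $(q,d+1)$ is the preimage under $v$ of a hyperplane. The first isomorphism in \eqref{push}, Lemma~\ref{semi}\,(ii) and \eqref{upper} show that $K$ satisfies the hypothesis of Proposition~\ref{parallel}. So for a general linear subspace $L\subset\PP^d_k$ of codimension $i$,
$$b(L,K_1)=b(L\times\PP^M_k,K)\le(14d)^dB/q^i.$$

Since $\pi$ is affine and quasi-finite and $F$ is a finite universal homeomorphism, the second isomorphism in \eqref{push} shows that $K_1$ is perverse and that $H^{d+i}_c(U,\sL)=H^i(\PP^d_k,K_1)$. The complement of $L$ is a union of $i$ affine open sets, so $H^i(\PP^d_k\smallsetminus L,K_1)=0$ by (P1). Thus $H^i(\PP^d_k,K_1)$ is a quotient of $H^i_L(\PP^d_k,K_1)$, which equals $H^{-i}(L,K_1)$ by (P3). Its dimension is at most $b(L,K_1)$, and the theorem follows.
\end{proof}

\begin{rmk}
The exponent of $q$ is optimal. Take $V=(\mathbb G_m\smallsetminus\{1\})^d$ and $U=(\mathbb G_m\smallsetminus\mu_q)^d$, with $\pi$ the $q$-th power map. Then $\delta=q^d$ and $\dim H^{d+i}_c(U,\Lambda)=\binom di(q+1)^{d-i}$.
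\end{rmk}

\section{Growth in towers}

\begin{thm}\label{tower}
Let $(X_n)$ be a perfectoid tower, $f:Y\to X_0^\circ$ a morphism of varieties, and $Y_n=Y\times_{X_0}X_n$. There is a sequence $\varepsilon_n\to0$ such that
$$\dim H^i_c(Y_n,\sL)\le\varepsilon_n\,\delta_n\,\rk\sL\qquad\text{for } i>\dim(Y\times_{X_0}Y),$$
for every local system $\sL$ on $Y_n$ over every field of characteristic different from $p$. If $Y$ is smooth of pure dimension $d$ and $f$ is semismall, the same bound holds for $H^i(Y_n,\sL)$ with $i<d$.
\end{thm}

\begin{proof}
The last assertion follows from the first by Poincar\'e duality. We call a family of cohomology groups \emph{negligible} if it satisfies a bound of the stated form.

Let $x:X_{n_0}\to\PP^N$ be as in Proposition~\ref{roots}. Let $Z$ be a locally closed subvariety of $X_{n_0}$ lying over $X_0^\circ$, with preimage $Z_n$ in $X_n$. We first show, by induction on $d=\dim Z$, that $H^i_c(Z_n,\sL)$ is negligible for $i>d$. This is trivial for $d=0$. For $d\geq1$, the induction hypothesis and excision allow us to remove closed subsets of smaller dimension, so we may assume $Z$ irreducible. The closure of $x(Z)$ in $\PP^N_O$ has special fibre of dimension $d$. Hence there are linear forms $l_0,\dots,l_d$ over $O$ without common zero on it. The morphism $\pi=l\circ x:Z\to\PP^d$ is quasi-finite and dominant. After shrinking $Z$ it is finite \'etale, of degree $e$ say, over the complement $V$ of a hypersurface. None of these choices depends on $q$ or $n$. Given $q$, Lemma~\ref{perm} shows that $Z_n\to\PP^d$ is $q$-divisible for large $n$, and $Z_n\to V$ is finite \'etale of degree at most $e\delta_n$. By Theorem~\ref{estimate},
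$$\dim H^i_c(Z_n,\sL)\le\frac{c(V)\,e}{q}\,\delta_n\rk\sL\qquad\text{for }i>d.$$
Since $q$ is arbitrary, the claim follows. It holds also for locally closed $Z\subset X_0^\circ$, as we see by applying it to $Z_{n_0}$.

By \cite[Corollaire~5.1]{Ver76}, $X_0^\circ$ is a finite disjoint union of irreducible locally closed subvarieties $Z$ over which $f$ is a topological fibre bundle. By excision we may assume that $Y$ lies over one of them, with fibre $\Phi$. Then $f_n:Y_n\to Z_n$ is a bundle with the same fibre. The variety $\Phi$ is a finite union of open simplices in a triangulation of a compactification. Hence $R^jf_{n!}\sL$ is a local system whose rank is at most $\rk\sL$ times the number of these simplices, and it vanishes for $j>2\dim\Phi$. The Leray spectral sequence shows that $H^i_c(Y_n,\sL)$ is negligible for $i>\dim Z+2\dim\Phi=\dim(Y\times_ZY)$.
\end{proof}

\begin{thm}\label{singer}
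Let $X$ be a smooth connected projective complex variety of dimension $d$. Let $A\to X$ be a principally polarized abelian scheme whose classifying morphism $X\to\sA_g$ is semismall. For every $\varepsilon>0$ there is an integer $m\geq1$ such that
\begin{equation}\label{final}
\dim H^i(X',\sL)\le\varepsilon\,[X':X]\,\rk\sL\qquad\text{for } i\ne d,
\end{equation}
for every connected finite \'etale cover $X'\to X$ on which $A[m]$ is constant, and every local system $\sL$ on $X'$ over any field. One can take $m=5\cdot6^n$ with $n$ large. For fields of characteristic different from a given prime $p$, one can take $m=Np^n$ with $n$ large, for any fixed $N\ge3$ prime to $p$.
\end{thm}

\begin{proof}
Fix $p$ and $N$, and regard $X$ as a variety over $C$. Apply Theorem~\ref{tower} to the tower of Theorem~\ref{scholze} and to $Y=X\times_{\sA_g}X_0^\circ$. As $Y$ is smooth and proper, the bound holds for $H^i(Y_n,\sL)$ for all $i\ne d$. The cover $Y_n\to X$ is a torsor under $\mathrm{GSp}_{2g}(\ZZ/Np^n)$, of degree at least $\delta_n$. Its components are thus all isomorphic, over $X$, to one connected cover $X''$. Given a local system on $X''$, put a copy of it on every component and divide the bound by the number of components. This gives \eqref{final} for $X''$ when $n$ is large.

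A connected cover $X'$ on which $A[Np^n]$ is constant factors through $X''$. Pushing a local system forward from $X'$ to $X''$ preserves its cohomology and multiplies its rank by $[X':X'']$. So \eqref{final} holds for $X'$, in every characteristic different from $p$. Taking $N=5$ and both $p=2$ and $p=3$, we cover all fields.
\end{proof}

\begin{cor}\label{limit}
Let $X$ be as in Theorem~\ref{singer}, and let $X'$ run through the directed set of connected finite \'etale covers of $X$.
\begin{itemize}
\item[\rm(i)] Uniformly in the field $\Lambda$, the quotient $b_i(X',\Lambda)/[X':X]$ tends to $0$ for $i\ne d$, and to $(-1)^d\chi(X)$ for $i=d$.
\item[\rm(ii)] If $\pi_1(X)$ is residually finite, these limits are the $L^2$-Betti numbers of $X$.
\item[\rm(iii)] For $i\ne d$, the minimal number of generators of $H_i(X',\ZZ)$ is $o([X':X])$.
\end{itemize}
\end{cor}

\begin{proof}
Part (i) follows from \eqref{final} and the multiplicativity of the Euler characteristic. For (ii), apply \cite{Luc94} with $\Lambda=\QQ$ to a cofinal tower of Galois covers. For (iii), the number of generators is at most $\max_\ell b_i(X',\FF_\ell)$.
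\end{proof}

\begin{rmks}\label{examples}
(i) For Corollary~\ref{limit} it suffices that some finite \'etale cover of $X$ have a semismall morphism to $\sA_g$. A finite morphism of this kind exists for compact locally symmetric varieties commensurable with a component of a Shimura variety of abelian type. These include all closed arithmetic complex hyperbolic manifolds \cite[\S2.3]{Del79}. It also exists for smooth projective varieties which are finite over a moduli stack of pointed curves of genus at least $2$, such as Kodaira fibrations. There one uses the Jacobians of the curve and of the Kodaira--Parshin covers branched at the marked points, and finiteness follows from the theorems of Torelli and de Franchis. The existence of such a finite morphism is inherited by products, by smooth subvarieties and by smooth branched covers.

(ii) The conclusion of Proposition~\ref{roots} passes to products of towers, by the Segre embedding. The tower of multiplication by $p^n$ on an abelian variety $J$ is perfectoid \cite{BGH+22}. So the proofs above give Corollary~\ref{limit} also for semismall morphisms $X\to\sA_g\times J$.
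\end{rmks}

\appendix
\section{Two geometric lemmas}

Both statements are standard. We include proofs in the form in which they are used above.

\begin{lem}\label{lift}
{\rm(i)} Let $\mathcal W$ be an integral flat $O$-scheme of finite type, and $W^\circ$ a dense open subset of its generic fibre. Every closed point $w$ of $\mathcal W_k$ is the specialization of a point of $W^\circ(C)$.

{\rm(ii)} Let $Z$ be a variety finite over $\mathbb A^N=\Spec C[t_1,\dots,t_N]$. Let $c$ be a regular function on $Z$ with $|c(z)|\le1$ for all $z\in Z(C)$ lying over $O^N$. Then $c$ is integral over $O[t_1,\dots,t_N]$.
\end{lem}

\begin{proof}
(i) We may assume $\mathcal W$ affine and $W^\circ=\{h\neq0\}$ for a function $h$ on $\mathcal W$. Descend $\mathcal W$, $w$ and $h$ to $O_E$, for a finite extension $E/\QQ_p$. The local ring at $w$ is a noetherian domain. A prime ideal which is maximal among those not containing $ph$ has one-dimensional quotient. It defines a closed subscheme which is flat and quasi-finite over $O_E$ at $w$. As $O_E$ is henselian, this yields an $O$-point through $w$ on which $h\ne0$.

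(ii) We may assume $Z$ irreducible and $c\ne0$. Let $R$ be the image of $O[t_1,\dots,t_N]$ in $\sO(Z)$. If $c$ is not integral over $R$, then $1/c$ is not a unit of $R[1/c]$. It is a unit of $R[1/c]\otimes_OC$, since $Z$ is finite over $\mathbb A^N$. So $1/c$ vanishes at a closed point of the special fibre of $\Spec R[1/c]$. By (i) this point lifts to a point in the image of $Z\smallsetminus\{c=0\}$. We obtain $z\in Z(C)$ over $O^N$ with $|c(z)|>1$, a contradiction.
\end{proof}

\begin{lem}\label{refine}
Let $X$ be a projective variety with an ample line bundle $L$, and let an open cover of $X^{\rm ad}$ be given. There are sections $x_0,\dots,x_N$ of a positive power of $L$, without common zero, such that each set $\{|x_j|\le|x_i|\text{ for all }j\}$ lies in a member of the cover.
\end{lem}

\begin{proof}
Call \emph{standard} a set $\{|f_a|\le|f_0|\text{ for all }a\}$, where the $f_a$ are finitely many sections of a positive power of $L$ without common zero. The standard sets form a basis of the topology. Indeed, embed $X$ by sections $y_j$ of a power of $L$. The affinoid $\{|y_j|\le|y_0|\text{ for all }j\}$ has a basis of rational subsets $\{|F_a|\le|F_0|\text{ for all }a\}$, where the $F_a$ are forms in the $y_j$ over $C$ of some degree $e$, one of which is $cy_0^e$ with $c\in C^\times$. Such a subset is the standard set defined by the sections $F_ay_j$ and $cy_j^{e+1}$, with $f_0=F_0y_0$. The same holds with any $y_i$ in place of $y_0$.

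Refine the cover by standard sets $S_1,\dots,S_n$, where $S_t$ is defined by sections $f_{t,a}$. Take for the $x_i$ the products $f_{1,a_1}\cdots f_{n,a_n}$ in which at least one index $a_t$ is $0$. Every point lies in some $S_t$. So at every point the largest absolute value among all the products is attained by some $x_i$, and the $x_i$ have no common zero. Where $|x_i|$ is largest, each factor of $x_i$ is largest in its own family. If $x_i$ has $a_t=0$, this locus is therefore contained in $S_t$.
\end{proof}

\end{document}
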